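\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}

\title{The permanent of a random sign matrix, up to a polynomial factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_n$ be an $n\times n$ matrix of independent uniform signs. Tao and Vu showed that $|\per A_n|\ge n^{-o(n)}\sqrt{n!}$ with high probability. We prove that $|\per A_n|\ge n^{-C}\sqrt{n!}$ with high probability for an absolute constant $C$, which determines the permanent up to a polynomial factor. For centered i.i.d.\ entries of variance one we show that $|\per A_n|=e^{o(n)}\sqrt{n!}$. For symmetric laws with a fourth moment we prove the circular law for the roots of the permanental polynomial, which Fyodorov conjectured for Ginibre matrices.
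\end{abstract}
\maketitle

\section{Introduction}

Let $\xi$ be a complex random variable with $\E\xi=0$ and $\E|\xi|^2=1$, and let $A_n=(a_{ij})$ be an $n\times n$ matrix of independent copies of $\xi$. Its permanent is
$$\per A_n:=\sum_{\sigma\in\mathfrak S_n}a_{1\sigma(1)}\cdots a_{n\sigma(n)}\,.$$
The summands are orthogonal, so $\E|\per A_n|^2=n!$ and the permanent is rarely much larger than $\sqrt{n!}$. The difficulty is to show that it is rarely much smaller.

For uniform signs, Tao and Vu \cite{TV} proved that $|\per A_n|\ge n^{-o(n)}\sqrt{n!}$ with high probability. Kwan and Sauermann \cite{KS} obtained the same bound for symmetric sign matrices, and Hunter, Kwan and Sauermann \cite{HKS} showed that $\per A_n$ takes any given value with exponentially small probability. The determinant is within a polynomial factor of $\sqrt{n!}$ (see \cite{NV}), and one expects the same of the permanent. Aaronson and Arkhipov \cite{AA} drew attention to the gap between $n^{-o(n)}$ and $n^{-O(1)}$ when they stated their permanent anticoncentration conjecture for Gaussian matrices. Koehler and Leung \cite{KL} recently proved that conjecture by an argument which rests on an exact Gaussian integral. For signs we know of no earlier improvement on the order of magnitude in \cite{TV}. Our main result closes this gap.

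\begin{theorem}\label{thm:main}
Let $\xi$ be a uniform sign or, more generally, a bounded symmetric real random variable with $\E\xi^2=1$ and $\E\xi^4<3$. There is a constant $C=C(\xi)$ such that
$$\lim_{n\to\infty}\P\big(|\per A_n|\ge n^{-C}\sqrt{n!}\,\big)=1\,.$$
\end{theorem}

We do not find the best exponent $C$, and our failure probability is only $o(1)$, whereas the conjecture of \cite{AA} also asks for a polynomial dependence on that probability. For a general law we determine the exponential order.

\begin{theorem}\label{thm:general}
If $\E\xi=0$ and $\E|\xi|^2=1$, then $\frac1n\log\big(|\per A_n|/\sqrt{n!}\big)\to0$ in probability.
\end{theorem}

Fyodorov \cite{F} studied the permanental polynomial $P_n(z):=\per(zI-n^{-1/2}A_n)$ and conjectured that for complex Gaussian $\xi$ its roots fill the unit disk uniformly. We prove this for a class of laws which contains both Gaussians and signs. Call $\xi$ \emph{admissible} if $\xi$ and $-\xi$ have the same law, $\E|\xi|^2=1$ and $\E|\xi|^4<\infty$.

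\begin{theorem}\label{thm:roots}
If $\xi$ is admissible, then the empirical measure of the roots of $P_n$ converges weakly in probability to the uniform measure on the unit disk.
\end{theorem}

We describe the strategy in Section \ref{ss:outline} and prove an anticoncentration estimate for the last rows of the matrix in Section \ref{sec:anticon}. Theorem \ref{thm:main} is proved in Section \ref{sec:main} and the other two theorems in Section \ref{sec:general}.

\subsection{Outline of the strategy and our contribution}\label{ss:outline}

We take two ideas from the work of Michelen and Vu \cite{MV} on derivatives of random polynomials, which builds on Angst, Malicet and Poly \cite{AMP}. The first is that when the small-ball probability of one multilinear form is too large to be summed, one should ask for many such forms to be small at once. The second is decoupling, which goes back to Costello, Tao and Vu \cite{CTV}: differences along independent copies lower the degree until the linear Littlewood--Offord theorem applies.

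To see the need for the first idea, try to replace the rows of a sign matrix by Gaussian rows, one at a time. Since $|\cos\theta|\le e^{-\theta^2/2}$ for $|\theta|\le\pi/2$, each replacement can only increase the Laplace transform of $|\per A_n|^2$, apart from an error caused by large $\theta$. This error is a Littlewood--Offord probability. It may a priori be of order $n^{-1/2}$, and it must be summed over $n$ rows. We therefore look at all minors of a given order simultaneously. For a random rectangular matrix $A$ put
$$S_k(A):=\sum_{|I|=|J|=k}|\per A_{I,J}|^2,\qquad M_k(A):=\frac{S_k(A)}{\E S_k(A)}\,.$$
As a function of one row, $S_k(A)$ is a constant plus a quadratic form. Suppose that the minors omit about $C\log n$ rows and columns. Our main new observation is that this form then has large effective rank, because otherwise the fourth moment of a permanent would be larger than it is. This brings the error per row down to $O(n^{-9})$, and the Gaussian inequality of \cite{KL} gives the following.

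\begin{lemma}\label{lem:minors}
Let $\xi$ be as in Theorem \ref{thm:main}. There is a constant $C_0$ such that for $m=\lceil C_0\log n\rceil$ we have
$$\P\big(M_{n-2m}(A_{n-m})\le n^{-2}\big)=O(n^{-3/16})\,.$$
\end{lemma}

It remains to add $m$ rows and $m$ columns, losing only a constant factor for each. Following a single large minor, as in the last stage of \cite{TV}, would cost a factor $n^{m}$. We follow the $\ell^2$ mass of the minors instead, and we finish by decoupling.

\begin{lemma}\label{lem:last}
Let $\xi$ be admissible. There are a constant $C_1$ and a sequence $\eps_m\to0$, depending only on $\xi$, with the following property. Let $X$ be the sum of a deterministic $m\times b$ matrix and a matrix of independent copies of $\xi$. Then for all complex numbers $\psi(J)$, indexed by the $m$-element subsets of $[b]$,
$$\P\Big(\Big|\sum_J\psi(J)\per X_J\Big|^2<C_1^{-m}\,m!\sum_J|\psi(J)|^2\Big)\le\eps_m\,.$$
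\end{lemma}

\subsection{Notation}

We write $[b]=\{1,\dots,b\}$. The submatrix of $A$ with rows $I$ and columns $J$ is $A_{I,J}$, and $X_J$ consists of the columns $J$ of $X$. Constants $c,C>0$ may depend on the law of $\xi$ and may change from line to line. ``With high probability'' means with probability tending to one.

For a vector $\psi=(\psi(J))_{J\subset[b]}$ let $\|\psi\|$ be its Euclidean norm. Put $\partial_j\psi(J)=\psi(J\cup\{j\})$ if $j\notin J$ and $\partial_j\psi(J)=0$ otherwise, and let $D_x=\sum_jx_j\partial_j$. If $\psi$ is supported on $m$-element sets and $X$ has rows $x_1,\dots,x_m$, then
\begin{equation}\label{eq:D}
\sum_J\psi(J)\per X_J=(D_{x_m}\cdots D_{x_1}\psi)(\varnothing)\,.
\end{equation}

\section{Anticoncentration of the last rows via decoupling}\label{sec:anticon}

In this section $\xi$ is admissible, and we prove Lemma \ref{lem:last}. Say that a function has \emph{degree at most $\ell$} if it is a sum of functions, each depending on at most $\ell$ of its variables. We start with the form of decoupling that we need. Related statements appear in \cite{Kane,MNV}.

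\begin{lemma}\label{lem:decouple}
Let $Y=(Y_1,\dots,Y_L)$ have independent coordinates and let $f$ be a complex function of degree at most $\ell$. Obtain $Y^*$ from $Y$ by replacing a uniformly chosen coordinate with an independent copy. Then for $\tau>0$,
$$\P\big(|f(Y^*)-f(Y)|>\tau|f(Y)|\big)\le\eta_\ell(L,\tau),$$
where $\eta_\ell(L,\tau)$ depends only on $\ell,L,\tau$ and tends to $0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Condition on two independent copies of $Y$, and let a uniform point $\sigma\in\{0,1\}^L$ decide which copy supplies each coordinate. This reduces the lemma to functions $f$ on the cube. Write $\Delta_if$ for the value of $f$ with $\sigma_i=1$ minus its value with $\sigma_i=0$. We must bound $\P(|\Delta_if(\sigma)|>\tau|f(\sigma)|)$ for uniform $i$. We use induction on $\ell$; the case $\ell=0$ is trivial.

Fix a large integer $t$. Choose $i_1,\dots,i_t$ independently and uniformly, and let $\mathcal C$ be the subcube through $\sigma$ in these directions. Let $\mathcal G$ be the event that the indices are distinct and
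$$|\Delta_{i_{s'}}\Delta_{i_s}f|\le|\Delta_{i_s}f|/(10t)\quad\text{on }\mathcal C,\text{ for all }s\ne s'.$$
Each $\Delta_if$ has degree at most $\ell-1$. Flipping any prescribed subfamily of the chosen coordinates of $\sigma$ gives a uniform point independent of the indices. Hence
$$\P(\mathcal G^c)\le t^2/L+t^22^t\eta_{\ell-1}(L,1/(10t))\,.$$

Condition on the indices and on $\mathcal C$, and suppose that $\mathcal G$ holds. Then $\sigma$ is uniform on $\mathcal C$. Since $e^{1/10}-1<1/8$, there are numbers $a_s$ with $|\Delta_{i_s}f-a_s|\le|a_s|/8$ throughout $\mathcal C$. Let $r=\lfloor\sqrt t\rfloor$ and let $a$ be the $r$th largest of the $|a_s|$. If $|\Delta_{i_s}f(\sigma)|>\tau|f(\sigma)|$ for at least $r$ values of $s$, then $|f(\sigma)|<2a/\tau$. We bound the probability of the last event, and may assume $a>0$.

After multiplying $f$ by $\sqrt{-1}$ if necessary, at least $r/2$ indices satisfy $|\Re a_s|\ge|a_s|/\sqrt2$ and $|a_s|\ge a$. In each of these directions $\Re f$ changes by at least $a/2$, with a constant sign. Fix the other coordinates and orient these directions so that $\Re f$ increases. A chain in the set $\{|\Re f|<2a/\tau\}$ has at most $1+8/\tau$ elements, so the set is a union of that many antichains. By Sperner's theorem, as in \cite{Erdos}, it has probability at most $C(1+1/\tau)r^{-1/2}$. Averaging over $s$ gives
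$$\P\big(|\Delta_{i_1}f(\sigma)|>\tau|f(\sigma)|\big)\le r/t+C(1+1/\tau)r^{-1/2}+\P(\mathcal G^c)\,.$$
Let $L\to\infty$ and then $t\to\infty$.
\end{proof}

We also need linear estimates in a Hilbert space. Below, the $\xi_j$ are independent copies of $\xi$.

\begin{fact}\label{fact:linear}
Let $h,v_1,v_2,\dots$ be finitely many vectors in a Hilbert space. Put $\sigma^2=\sum\|v_j\|^2>0$ and $W=h+\sum\xi_jv_j$. Then $\P(\|W\|^2\ge\sigma^2/2)\ge c$. If $\max_j\|v_j\|^2\le\delta\sigma^2$, then $\P(\|W\|^2\le\delta\sigma^2)\le C\sqrt\delta$.
\end{fact}

\begin{proof}
For $h=0$ the first bound follows from $\E\|W\|^4\le C\sigma^4$ and the Paley--Zygmund inequality. It extends to all $h$ by symmetry, since $\max(\|h+y\|,\|h-y\|)\ge\|y\|$.

For the second bound we may assume $\delta<1/10$. Form $L=\lfloor1/(5\delta)\rfloor$ disjoint blocks of indices, on each of which $\sum\|v_j\|^2$ lies in $[4\delta\sigma^2,5\delta\sigma^2]$. Except with probability $e^{-cL}$, at least $cL$ of the block sums have squared norm at least $2\delta\sigma^2$. The block sums are symmetric and independent, so we may multiply them by independent signs. Kleitman's theorem \cite{Kleitman} states that if $q$ vectors have norm at least $1$, then an open ball of radius $1$ contains at most $\binom q{\lfloor q/2\rfloor}$ of their $2^q$ signed sums. This gives the bound.
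\end{proof}

The next lemma describes the effect of one row. The argument with parents and children is adapted from \cite{TV}.

\begin{lemma}\label{lem:row}
Let $P\subset[b]$, and let $\psi\ne0$ be supported on sets $J$ with $|J\cap P|=t\ge1$. For any vector $h$, the ratio
$$\zeta:=\frac{\|h+\sum_{j\in P}\xi_j\partial_j\psi\|^2}{t\|\psi\|^2}$$
satisfies the following bounds.
\begin{enumerate}
\item[(a)] $\P(\zeta\ge1/2)\ge c$.
\item[(b)] $\P(\zeta<1/(12t|P|))\le2e^{-ct}$.
\item[(c)] $\P(\zeta<t^{-6}/12)\le Ct^{-2}$.
\item[(d)] $\E[\zeta^{-1/20};\ \zeta\ge t^{-6}/12]\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p_j=\|\partial_j\psi\|^2/\|\psi\|^2$, so that $p_j\le1$ and $\sum_{j\in P}p_j=t$. Fact \ref{fact:linear} gives (a), and also $\P(\zeta\le\delta)\le C\sqrt\delta$ for $\delta\ge1/t$. For $t^{-6}/12\le\delta\le1/t$ it follows that $\P(\zeta\le\delta)\le Ct^{-1/2}\le C\delta^{1/12}$. This proves (d).

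Now let $B\subset P$ satisfy $\sum_{j\in B}p_j\ge t/2$. The sets $J$ with $|J\cap B|\ge t/4$ carry at least a third of $\|\psi\|^2$. The \emph{children} of such a set are the sets $J\setminus\{j\}$ with $j\in J\cap B$. The coordinate of $h+\sum\xi_l\partial_l\psi$ at this child is $\xi_j\psi(J)$ plus a function of $(\xi_l)_{l\notin J}$. Given those variables the children are independent, and each has a coordinate of squared modulus at least $|\psi(J)|^2/2$ with probability at least $c$. So $J$ fails to have such a child with probability at most $e^{-ct}$.

By Markov's inequality, except with probability $2e^{-ct}$ the sets having such a child carry at least a sixth of $\|\psi\|^2$. Every child has at most $|B|$ parents. Therefore
\begin{equation}\label{eq:children}
\P\big(\zeta<1/(12t|B|)\big)\le2e^{-ct}.
\end{equation}
The choice $B=P$ gives (b). For (c), take $B=\{j\in P:p_j>t^{-4}\}$, so that $|B|\le t^5$. If $\sum_{j\in B}p_j\ge t/2$, use \eqref{eq:children}. Otherwise condition on $(\xi_j)_{j\in B}$ and apply Fact \ref{fact:linear} to $P\setminus B$ with $\delta=2t^{-5}$. This gives $\P(\zeta\le t^{-5})\le Ct^{-5/2}$.
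\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:last}]
Normalize $\|\psi\|=1$. Fix integers $\ell,L\ge1$ and let $m$ be large in terms of them. The constants below do not depend on $\ell$ or $L$, and the $o(1)$ terms are uniform in $b$, $\psi$ and the deterministic part of $X$. By considering a uniformly random partition, we find a partition of $[b]$ into $L$ classes such that the sets $J$ meeting every class in at least $m/(2L)$ points carry at least half of $\|\psi\|^2$.

\emph{Step 1: moving the mass into one class.} Fix a class $P$. Let $\Pi_{t,u}$ restrict a vector to the sets with $t$ elements outside $P$ and $u$ elements in $P$. Choose $t_0+u_0=m$ with $u_0\ge m/(2L)$ and $\|\Pi_{t_0,u_0}\psi\|^2\ge1/(2m)$. We reveal the first $m-\ell$ rows of $X$ in turn and define a walk started at $(t_0,u_0)$.

Suppose that the walk is at $(t,u)$, that $\phi=D_{x_i}\cdots D_{x_1}\psi$ is the current vector, and that $x$ is the next row. Put
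$$\zeta^{\rm out}=\frac{\|\Pi_{t-1,u}D_x\phi\|^2}{t\|\Pi_{t,u}\phi\|^2}\quad(\text{if }t\ge1),\qquad\zeta^{\rm in}=\frac{\|\Pi_{t,u-1}D_x\phi\|^2}{u\|\Pi_{t,u}\phi\|^2}\,.$$
Given the past and the entries of $x$ in $P$, Lemma \ref{lem:row} applies to $\zeta^{\rm out}$ with the set $[b]\setminus P$ and the vector $\Pi_{t,u}\phi$. The contributions of $\Pi_{t-1,u+1}\phi$ and of the deterministic part of $x$ are absorbed in $h$. In the same way the lemma applies to $\zeta^{\rm in}$ with the set $P$.

Say that $\zeta^{\rm out}$ \emph{succeeds} if it is at least $t^{-6}/12$, and that $\zeta^{\rm in}$ succeeds if it is at least $u^{-6}/12$. Abort the walk if $t\ge1$ and $u<u_0/2$, or if $\zeta^{\rm in}$ fails. Otherwise move to $(t-1,u)$ if $t\ge1$ and $\zeta^{\rm out}$ succeeds, and to $(t,u-1)$ in the remaining cases. Since $u_0/2>\ell+1$, a walk which is not aborted ends at $(0,\ell)$.

By parts (a) and (c) of Lemma \ref{lem:row}, $\zeta^{\rm out}$ fails with conditional probability at most $f_t:=\min(1-c,Ct^{-2})$. The expected number of such failures is at most $\sum_tf_t/(1-f_t)\le C$. So the first reason for aborting occurs with probability at most $C/u_0$. The probability that $\zeta^{\rm in}$ fails is at most $Cm/u_0^2$ in total while $t\ge1$, and at most $\sum_{u>\ell}Cu^{-2}$ in total while $t=0$. Hence the walk is aborted with probability at most $C/\ell+o(1)$.

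Let $\zeta_i$ be the ratio used in the $i$th move, and put $\zeta_i=1$ if no such move is made. By part (d), the conditional expectation of $\zeta_i^{-1/20}$ given the past is at most $C$. Markov's inequality then gives $\prod\zeta_i\ge C^{-m}$ except with probability $2^{-m}$, for a larger constant $C$. If the walk is not aborted, the vector $\psi'=D_{x_{m-\ell}}\cdots D_{x_1}\psi$ satisfies
$$\|\Pi_{0,\ell}\psi'\|^2\ge\frac1{2m}\,\frac{t_0!\,u_0!}{\ell!}\prod_i\zeta_i\,.$$
Note that $t_0!\,u_0!\ge2^{-m}m!$. For a suitable constant $C_2$, put $\alpha=C_2^{-m}m!$ and call $P$ \emph{good} if $\|\Pi_{0,\ell}\psi'\|^2\ge\alpha/\ell!$. We have shown that each class is good with probability at least $1-C/\ell-o(1)$. By Markov's inequality, at least half of the classes are good with probability at least $1-2C/\ell-o(1)$.

\emph{Step 2: decoupling the classes.} Condition on the first $m-\ell$ rows, and suppose that at least half of the classes are good. Let $Y_q$ be the block of entries of the last $\ell$ rows lying in the $q$th class. By \eqref{eq:D}, the sum in the lemma is a function $f(Y_1,\dots,Y_L)$ of degree at most $\ell$.

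If class $q$ is good, fix all other blocks and apply Lemma \ref{lem:row}(a) to the last $\ell$ rows in turn. We obtain $|f|^2\ge2^{-\ell}\alpha$ with conditional probability at least $c^\ell$. Thus, whatever the value of $Y$, we have $|f(Y^*)|^2\ge2^{-\ell}\alpha$ with conditional probability at least $c^\ell/2$. Lemma \ref{lem:decouple} yields
$$\frac{c^\ell}2\,\P\big(|f(Y)|^2<2^{-\ell-2}\alpha\big)\le\P\big(|f(Y^*)-f(Y)|>|f(Y)|\big)\le\eta_\ell(L,1)\,.$$
With $C_1=2C_2$, the probability in the lemma is therefore at most $2C/\ell+2c^{-\ell}\eta_\ell(L,1)+o(1)$. Let $m$, $L$ and $\ell$ tend to infinity, in that order.
\end{proof}

\section{Main Lemmas and Proof of Theorem \ref{thm:main}}\label{sec:main}

We begin with two facts about permanents. The first is the real case of the inequality of Koehler and Leung \cite{KL}, and we include their argument for completeness.

\begin{fact}\label{fact:KL}
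Let $G_k$ be a $k\times k$ matrix of independent real standard Gaussians, and let $\chi_j^2$ be independent chi-squared variables with $j$ degrees of freedom. For $s>0$,
$$\E e^{-s(\per G_k)^2/2}\le\E e^{-s\chi_1^2\cdots\chi_k^2/2}\le C(s\,k!)^{-1/4}k^{5/16}.$$
\end{fact}

\begin{proof}
For $k\ge2$ and $t\in\R^k$, let $\Phi(t)=\E e^{i\per G}$, where $G$ is $G_k$ with its last row replaced by $t$. Let $X,Y\in\R^{k-1}$ be the random parts of the first two columns. Then
$$\per G=t_1\langle v,Y\rangle+t_2\langle v,X\rangle+X^{\mathsf T}TY,$$
where the vector $v$ and the symmetric matrix $T$ depend only on the other columns. Let $\tau_j$ be the eigenvalues of $T$, and let $v_j$ be the coordinates of $v$ in an orthonormal eigenbasis. Integrating $e^{i\per G}$ over $X$ and $Y$ gives
$$\prod_j(1+\tau_j^2)^{-1/2}\exp\Big(-\frac{(t_1^2+t_2^2)v_j^2+2it_1t_2\tau_jv_j^2}{2(1+\tau_j^2)}\Big)\,.$$
Hence $|\Phi(t)|\le\Phi(\sqrt{t_1^2+t_2^2},0,t_3,\dots,t_k)$. The function $\Phi$ is symmetric, so iteration gives $|\Phi(t)|\le\Phi(|t|,0,\dots,0)$.

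For $\varphi_k(u)=\E e^{iu\per G_k}$ this implies $\varphi_k(u)\le\E\varphi_{k-1}(u\chi_k)$, and so $\varphi_k(u)\le\E e^{-u^2\chi_2^2\cdots\chi_k^2/2}$. Averaging over a centered Gaussian $u$ of variance $s$ proves the first inequality. The second follows from $e^{-y}\le y^{-1/4}$ and $\E(\chi_j^2/j)^{-1/4}=1+5/(16j)+O(j^{-2})$.
\end{proof}

The second fact is a version of a classical count \cite{NRR,AA}. The shift $w$ will be needed only in Section \ref{sec:general}.

\begin{fact}\label{fact:fourth}
Let $A$ be an $n\times n$ matrix of independent symmetric entries with $\E|a_{ij}|^2\le1$ and $\E|a_{ij}|^4\le\kappa$. For $w\in\C$ put $V_n(w)=n!\sum_{j=0}^n|w|^{2j}/j!$. Then
$$\E|\per(A+wI)|^4\le e^\kappa(n+1)^6V_n(w)^2.$$
If all variances equal one, then $\E|\per(A+wI)|^2=V_n(w)$.
\end{fact}

\begin{proof}
Expand $\per(A+wI)=\sum_{F,\sigma}w^{|F|}\prod_{i\notin F}a_{i\sigma(i)}$, where $\sigma$ permutes $[n]\setminus F$. Orthogonality gives the last assertion, since $V_n(w)=\sum_F|w|^{2|F|}(n-|F|)!$.

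A quadruple $(F_s,\sigma_s)_{s\le4}$ contributes to the fourth moment only if every entry is used an even number of times. Label each used entry by the set of those $s$ which use it. In row $i$, and also in column $i$, the labels partition $\{s:i\notin F_s\}$. Let $\{U_t,U_t^c\}$, $t=1,2,3$, be the pairings of $[4]$. The set $\{s:i\in F_s\}$ must be $[4]$, $U_t$, $U_t^c$ or empty. Let $j,\alpha_t,\beta_t,N$ be the respective numbers of indices $i$, and put $\alpha=\sum\alpha_t$ and $\beta=\sum\beta_t$.

A row or column belonging to one of the last $N$ indices has either one entry labeled $[4]$ (type $0$), or two entries labeled $U_t$ and $U_t^c$ (type $t$). The entries with a given label form a matching, so the number $n_t$ of rows of type $t$ equals the number of columns of that type. The matchings labeled $[4]$, $U_t$, $U_t^c$ have sizes $n_0$, $n_t+\beta_t$, $n_t+\alpha_t$. The quadruples with given parameters therefore contribute at most
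$$\kappa^{n_0}|w|^{4j+2\alpha+2\beta}\,\frac{n!}{j!\,N!\prod_t\alpha_t!\beta_t!}\Big(\frac{N!}{n_0!\prod_tn_t!}\Big)^2n_0!\prod_t(n_t+\alpha_t)!\,(n_t+\beta_t)!\,,$$
with products over $t=1,2,3$. Use $\prod_t\binom{n_t+\alpha_t}{\alpha_t}\le\binom{N+\alpha}\alpha$, and the same inequality for $\beta$, to bound this by
$$\frac{\kappa^{n_0}}{n_0!}\cdot\frac{n!}{j!\,\alpha!\,\beta!\,N!}(N+\alpha)!\,(N+\beta)!\,|w|^{4j+2\alpha+2\beta}.$$
There are at most $(n+1)^6$ ways to split $\alpha$, $\beta$ and $N-n_0$ into three parts each. The first factor sums to at most $e^\kappa$. The second sums over $j+\alpha+\beta+N=n$ to $V_n(w)^2$.
\end{proof}

For the rest of this section $\xi$ is as in Theorem \ref{thm:main}, and $n$ is large. Since $\E\xi^4<3$, there is $\theta_0>0$ such that $|\E e^{i\theta\xi}|\le e^{-\theta^2/2}$ for $|\theta|\le\theta_0$. Call a vector or matrix \emph{mixed} if its entries are independent and each is either a copy of $\xi$ or a real standard Gaussian.

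\begin{fact}\label{fact:fourier}
Let $x$ be a mixed vector of length at most $2n$, and let $Q$ be positive semidefinite. If $Q_{jj}\le\log^{-2}n$ for all $j$ in a set $\cL$, then
$$\E e^{-x^{\mathsf T}Qx/2}\le\det(I+Q_{\cL,\cL})^{-1/2}+n^{-20}.$$
\end{fact}

\begin{proof}
Let $\theta$ be a centered Gaussian vector with covariance $Q$. The left side equals $\E_\theta\prod_j\E_xe^{i\theta_jx_j}$. This is at most $\E e^{-\sum_{j\in\cL}\theta_j^2/2}+\P(\max_{j\in\cL}|\theta_j|>\theta_0)$. The first term is the determinant factor, and the second is at most $4ne^{-\theta_0^2(\log n)^2/2}$.
\end{proof}

In the next three lemmas $A$ is a mixed matrix with $a=k+r$ rows and $b=k+m$ columns, where $k=(1+o(1))n$, $m\ge1$ and $r,m=O(\log^2n)$. For $|I|=k$ and $|J|=m$ put $\psi_I(J)=\per A_{I,J^c}$. Define the $b\times b$ positive semidefinite matrix $Q=Q_k(A)$ by
$$x^{\mathsf T}Qx=\sum_I\|D_x\psi_I\|^2.$$
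If $A^+$ is obtained by appending the row $x$ to $A$, then expansion along this row gives
\begin{equation}\label{eq:append}
S_{k+1}(A^+)=S_{k+1}(A)+x^{\mathsf T}Qx\,.
\end{equation}
The entry $Q_{jj}$ is the value of $S_k$ on $A$ with column $j$ deleted, and $\tr Q=mS_k(A)$. In particular $M_k(A)=\tr Q/\E\tr Q$. When $S_k(A)>0$, put
$$p_j=Q_{jj}/S_k(A),\qquad\lambda=\|Q\|/S_k(A)\le m,$$
and put $\lambda=0$ otherwise. We first show that the top eigenvalue of $Q$ is rarely a large part of its trace.

\begin{lemma}\label{lem:tilt}
We have $\E\big[M_k(A)^2e^{\lambda^2/(2m)}\big]\le Cn^6$.
\end{lemma}

\begin{proof}
Let $X$ and $Y$ be independent standard Gaussian matrices of sizes $m\times b$ and $a\times r$, and put
$$Z=\per\begin{pmatrix}A&Y\\X&0\end{pmatrix}=\sum_I\per(Y_{I^c,[r]})\sum_J\psi_I(J)\per X_J\,.$$
Then $\E[Z^2\mid A]=r!\,m!\,S_k(A)$, and
\begin{equation}\label{eq:count}
\E Z^2=\frac{a!\,b!}{k!}\ge\Big(1+\frac mk\Big)^{-r}(k+r+m)!\ge\frac12(k+r+m)!\,.
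\end{equation}
Fact \ref{fact:fourth} gives $\E Z^4\le Cn^6(\E Z^2)^2$. It is therefore enough to prove
\begin{equation}\label{eq:condensed}
\E[Z^4\mid A]\ge\E[Z^2\mid A]^2\,e^{\lambda^2/(2m)}.
\end{equation}

Fix $A$ with $S_k(A)>0$. Let $v$ be a unit top eigenvector of $Q$ and put $t=\lambda/(2m)\le1/2$. Write $\E_t$ for expectation when the rows of $X$ have covariance $I+tvv^{\mathsf T}$. Let $F_I\in(\R^b)^{\otimes m}$ be the symmetric tensor whose entry at distinct indices $j_1,\dots,j_m$ is $\psi_I(\{j_1,\dots,j_m\})$, and whose other entries vanish. Let $\mathcal N$ be the sum, over the $m$ tensor factors, of the projection $vv^{\mathsf T}$ acting on that factor. Then
$$\E_tZ^2=r!\sum_I\langle F_I,(1+t)^{\mathcal N}F_I\rangle,\qquad\frac{\sum_I\langle F_I,\mathcal NF_I\rangle}{\sum_I\|F_I\|^2}=\frac{v^{\mathsf T}Qv}{S_k(A)}=\lambda\,.$$
Jensen's inequality gives $\E_tZ^2\ge(1+t)^\lambda\E_0Z^2$. The density of the new law of $X$ with respect to the old one has second moment $(1-t^2)^{-m/2}$. By the Cauchy--Schwarz inequality,
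$$\E_0Z^4\ge(\E_0Z^2)^2(1+t)^{2\lambda}(1-t^2)^{m/2}.$$
Since $\log(1+t)\ge3t/4$ and $\log(1-t^2)\ge-4t^2/3$, this proves \eqref{eq:condensed}.
\end{proof}

Call $Q$ \emph{diffuse} if $Q\ne0$ and every mixed vector $x$ satisfies
$$\E_x\exp\Big(-n^{1/6}\,\frac{x^{\mathsf T}Qx}{2\tr Q}\Big)\le n^{-10}.$$
The next lemma provides a small-ball probability that can be summed over rows and columns.

\begin{lemma}\label{lem:diffuse}
There is a constant $C_0$ such that if $m\ge C_0\log n$, then
$$\P\big(M_k(A)\ge n^{-3}\text{ and $Q$ is not diffuse}\big)\le n^{-10}.$$
\end{lemma}

\begin{proof}
Put $\eps=1/300$ and $C_0=50\eps^{-2}$. By Lemma \ref{lem:tilt},
$$\P\big(M_k(A)\ge n^{-3},\ \lambda\ge\eps m\big)\le Cn^{12}e^{-\eps^2m/2}\le n^{-11}.$$

Next let $B=\{j:p_j>n^{-1/5}\}$, so that $|B|\le mn^{1/5}$, and let $u=\lfloor m/4\rfloor$. Write $A^T$ for $A$ with a set $T$ of $u$ columns deleted. Then $S_k(A^T)=\sum_I\sum_{J\supset T}\psi_I(J)^2$ and $\E S_k(A^T)\le(m/b)^u\E S_k(A)$.

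Suppose that $\sum_{j\in B}p_j\ge m/2$. The sets $J$ with $|J\cap B|\ge u$ then carry at least a third of $S_k(A)$. So some $T$ satisfies $S_k(A^T)\ge\frac13(mn^{1/5})^{-u}S_k(A)$. Apply Lemma \ref{lem:tilt} to each $A^T$, and use Markov's inequality and a union bound. We obtain
$$\P\Big(M_k(A)\ge n^{-3},\ \sum_{j\in B}p_j\ge\frac m2\Big)\le Cn^{12}\,b^u\Big(\frac mb\Big)^{2u}(mn^{1/5})^{2u}=Cn^{12}\Big(\frac{m^4n^{2/5}}b\Big)^u\le n^{-11}.$$

It remains to check that $Q$ is diffuse when $\lambda<\eps m$ and $\sum_{j\in B}p_j<m/2$. Put $Q'=n^{1/6}Q/\tr Q$ and $\cL=[b]\setminus B$. Then $Q'_{jj}\le n^{-1/30}$ on $\cL$. The eigenvalues of $Q'_{\cL,\cL}$ are at most $\eps n^{1/6}$ and have sum at least $n^{1/6}/2$. Concavity of the logarithm gives
$$\det(I+Q'_{\cL,\cL})^{-1/2}\le(1+\eps n^{1/6})^{-1/(4\eps)}=O(n^{-12}),$$
and Fact \ref{fact:fourier} finishes the proof.
\end{proof}

Applying this lemma to the transpose shows that no diagonal entry of $Q$ is large. This is the reason for omitting rows as well as columns.

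\begin{lemma}\label{lem:flat}
If $r,m\ge C_0\log n$, then $\P\big(M_k(A)\ge n^{-3},\ \max_jp_j>n^{-1/5}\big)\le Cn^{-9}$.
\end{lemma}

\begin{proof}
Fix $j$. Let $y$ be the $j$th column of $A$ and let $A'$ consist of the other columns. By \eqref{eq:append},
$$S_k(A)=S_k(A')+y^{\mathsf T}Q'y,\qquad Q'=Q_{k-1}(A'^{\mathsf T}),\qquad\tr Q'=(r+1)S_{k-1}(A')\,.$$
The entries of $A'$ are uniformly subgaussian. Expand a minor along a row $i\in I$ and take a union bound over the $e^{O(\log^3n)}$ choices of $(I,J,i)$. Except with probability $n^{-10}$, all minors of order $k$ satisfy
$$(\per A'_{I,J})^2\le n^{1/10}\sum_{l\in J}(\per A'_{I\setminus\{i\},J\setminus\{l\}})^2\qquad(i\in I).$$
Summing over $(I,J,i)$ gives $kS_k(A')\le n^{1/10}m\tr Q'$, and hence $\tr Q'\ge n^{4/5}S_k(A')$.

Suppose that this holds, and that $M_k(A)\ge n^{-3}$ and $p_j>n^{-1/5}$. Then $\tr Q'\ge n^{3/5}S_k(A)$. Since $\E\tr Q'\le\E S_k(A)$, it follows that
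$$M_{k-1}(A')\ge n^{-3}\qquad\text{and}\qquad y^{\mathsf T}Q'y\le n^{-3/5}\tr Q'.$$
By Lemma \ref{lem:diffuse}, the probability that the first inequality holds and $Q'$ is not diffuse is at most $n^{-10}$. If $Q'$ is diffuse, the second inequality has conditional probability at most $2n^{-10}$, because $y$ is independent of $A'$. Now sum over $j$.
\end{proof}

We can now carry out the replacement.

\begin{proof}[Proof of Lemma \ref{lem:minors}]
Put $k=n-2m$ and $s=n^2/\E S_k(A_{n-m})$. Replace the rows of $A_{n-m}$ by standard Gaussian rows, one at a time. Let $x$ be the row being replaced, let $A'$ consist of the other rows, and put $Q=Q_{k-1}(A')$. By \eqref{eq:append},
$$e^{-sS_k/2}=e^{-sS_k(A')/2}\,e^{-sx^{\mathsf T}Qx/2}.$$
The first factor is at most one and does not depend on $x$. For Gaussian $x$, the second factor has conditional mean $\det(I+sQ)^{-1/2}$. If $s\max_jQ_{jj}\le\log^{-2}n$, then by Fact \ref{fact:fourier} its conditional mean before the replacement is larger by at most $n^{-20}$.

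Suppose instead that $s\max_jQ_{jj}>\log^{-2}n$. Since $\E\tr Q\le\E S_k$, we have $M_{k-1}(A')\ge s\tr Q/n^2\ge n^{-3}$. By Lemmas \ref{lem:diffuse} and \ref{lem:flat}, outside an event of probability $Cn^{-9}$ the matrix $Q$ is then diffuse and satisfies $\max_jQ_{jj}\le n^{-1/5}\tr Q$. In that case $s\tr Q\ge n^{1/5}\log^{-2}n\ge n^{1/6}$, so the conditional mean of the second factor is at most $n^{-10}$.

Summing the errors over all rows gives
$$\E e^{-n^2M_k(A_{n-m})/2}\le\E e^{-n^2M_k(G_{n-m})/2}+Cn^{-8}.$$
The variable $M_k(G_{n-m})$ is an average of variables distributed as $(\per G_k)^2/k!$. By convexity and Fact \ref{fact:KL}, the right side is $O(n^{-1/2+5/16})$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m=\lceil C_0\log n\rceil$, $N=n-m$ and $k=n-2m$. Let $A$ be the upper left $N\times N$ block of $A_n$, let $Y$ be the transpose of the upper right $N\times m$ block, and let $X$ consist of the last $m$ rows. For $J\subset[n]$ with $|J|=m$, let $\psi(J)$ be the permanent of the first $N$ rows with the columns $J$ deleted. If $J\subset[N]$, then
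$$\psi(J)=\sum_{R\subset[N],\,|R|=m}\per A_{R^c,J^c}\,\per Y_R\,.$$
Condition on $A$ and apply Lemma \ref{lem:last} to each such $J$. By Markov's inequality, with probability at least $1-2\eps_m$ the sets $J$ for which its lower bound holds carry at least half of $S_k(A)$. On this event $\|\psi\|^2\ge\frac12C_1^{-m}m!\,S_k(A)$.

Now apply Lemma \ref{lem:last} to $\per A_n=\sum_J\psi(J)\per X_J$. Together with Lemma \ref{lem:minors} and \eqref{eq:count}, this shows that with high probability
$$|\per A_n|^2\ge\tfrac12C_1^{-2m}(m!)^2S_k(A)\ge\tfrac14C_1^{-2m}n^{-2}\,n!\,.$$
Since $m=O(\log n)$, the theorem follows.
\end{proof}

\section{Proofs of Theorems \ref{thm:general} and \ref{thm:roots}}\label{sec:general}

The logarithmic potential of the uniform measure on the unit disk is $U(z)=(|z|^2-1)/2$ for $|z|\le1$ and $U(z)=\log|z|$ for $|z|\ge1$. Both remaining theorems follow from a pointwise estimate.

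\begin{lemma}\label{lem:potential}
If $\xi$ is admissible, then $\frac1n\log|P_n(z)|\to U(z)$ in probability for every $z\in\C$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $z$. Put $w=-z\sqrt n$, $Z=\per(A_n+wI)$ and $V=V_n(w)$. Then $|Z|=n^{n/2}|P_n(z)|$, and Stirling's formula gives $\frac1{2n}\log(V/n^n)\to U(z)$. Since $\E|Z|^2=V$, it suffices to prove that $|Z|^2\ge e^{-o(n)}V$ with high probability.

Let $m=\lfloor n^{2/3}\rfloor$ and write $Z=\sum_J\psi(J)\per X_J$. Here $X$ consists of the last $m$ rows of $A_n+wI$, and $\psi(J)$ is the permanent of the other rows with the columns $J$ deleted. Put $S=\|\psi\|^2$. By Lemma \ref{lem:last} it is enough to show that $S\ge e^{-o(n)}V$ with high probability.

Fact \ref{fact:fourth} and the Paley--Zygmund inequality give $\P(|Z|^2\ge V/2)\ge cn^{-6}$. Also $|Z|^2\le S\sum_J|\per X_J|^2$. The last sum is at most the product of the squared $\ell^1$ norms of the rows of $X$, so its mean is at most $(Cn)^{2m}$. Hence
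\begin{equation}\label{eq:PZ}
\P\big(S\ge n^{-3m}V/2\big)\ge cn^{-6}.
\end{equation}

Let $F=\max(\log(S/V),-n)$. Orthogonality gives $m!\,\E S\le V$, so $\|F\|_p\le C_pn$ for each fixed $p$. Let $x$ be one of the first $n-m$ rows. Then $\psi=D_x\phi$, where $\phi$ does not depend on $x$ and is supported on sets of size $m+1$. By Lemma \ref{lem:row}(b) and the Cauchy--Schwarz inequality,
$$\|\phi\|^2/(12n)\le S\le n\|x\|^2\|\phi\|^2$$
except with probability $2e^{-cm}$. Resampling $x$ therefore changes $F$ by a variable of $L^p$ norm at most $C_p\log n$.

The same bound holds for the increments of the martingale obtained by revealing the rows in turn. Burkholder's inequality gives $\|F-\E F\|_p\le C_p\sqrt n\log n$. Taking $p=50$, we find $\P(|F-\E F|\ge n^{2/3})=o(n^{-6})$. Comparison with \eqref{eq:PZ} shows that $\E F\ge-Cn^{2/3}\log n$. Thus $F\ge-Cn^{2/3}\log n$ with high probability, as required.
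\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The upper bound follows from Markov's inequality. For the lower bound we compare $\xi$ with a lazy variable, as in \cite{KKS}. Let $\xi'$ be an independent copy of $\xi$, let $\beta$ be independent and uniform on $\{0,1\}$, and put $\eta=\beta(\xi-\xi')\mathbf 1_{|\xi-\xi'|\le R}$. Given $\delta>0$, choose $R$ so that $\E|\eta|^2\ge e^{-\delta}$. For $\theta\in\C$,
$$\big|\E e^{i\Re(\theta\xi)}\big|\le\tfrac12\Big(1+\big|\E e^{i\Re(\theta\xi)}\big|^2\Big)=1-\tfrac12\E\big[1-\cos\Re(\theta(\xi-\xi'))\big]\le\E e^{i\Re(\theta\eta)}.$$
Let $A_n'$ have independent entries distributed as $\eta$. The permanent is linear in each row. Integrating over one row at a time therefore gives
$$\big|\E e^{i\Re(\theta\per A_n)}\big|\le\E e^{i\Re(\theta\per A_n')}.$$
Averaging over a complex Gaussian $\theta$, we get $\E e^{-s|\per A_n|^2}\le\E e^{-s|\per A_n'|^2}$ for all $s>0$.

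After normalization $\eta$ is admissible. Lemma \ref{lem:potential} at $z=0$ gives $|\per A_n'|^2\ge e^{-2\delta n}n!$ with high probability. Taking $s=e^{3\delta n}/n!$, we conclude that $\P(|\per A_n|^2\le e^{-3\delta n}n!)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:roots}]
Let $\mu_n$ be the empirical measure of the roots and put $u_n=\frac1n\log|P_n|$. By Lemma \ref{lem:potential} and Fubini's theorem, every subsequence has a further subsequence along which, almost surely, $u_n\to U$ in Lebesgue measure on every disk $D$. Fix such a realization and write
$$u_n(z)=c_n+\int\log\frac{|z-y|}{\max(1,|y|)}\,d\mu_n(y),$$
where $c_n$ does not depend on $z$. The kernel is bounded in $L^2(D)$ uniformly in $y$, so the integral is bounded in $L^2(D)$. Convergence in measure then forces $c_n$ to be bounded. Hence $u_n$ is bounded in $L^2(D)$ and converges to $U$ in $L^1(D)$.

Taking Laplacians shows that $\mu_n$ converges vaguely to $\frac1{2\pi}\Delta U$, the uniform measure on the unit disk. This is a probability measure, so the convergence is weak. Since the original subsequence was arbitrary, $\mu_n$ converges weakly in probability.
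\end{proof}

\end{document}
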